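\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\qsim}{\sim_{\mathbf{Q}}}
\newcommand{\Supp}{\operatorname{Supp}}
\begin{document}
\title{{\bf A SHORT PROOF OF THE BOUNDEDNESS OF PLURICANONICAL MAPS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Tsuji, Hacon--McKernan and Takayama that $|mK_X|$ is birational for every complex projective $n$-fold $X$ of general type once $m$ exceeds a constant depending only on $n$. Beyond resolution of singularities and textbook facts, the only input is the Kawamata--Viehweg vanishing theorem. Log canonical centers are never cut down, and subadjunction, weak positivity and minimal models are not used. MSC: 14E05, 14J40.
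\end{abstract}
\tableofcontents

\section{Introduction}

A smooth projective variety $X$ is of general type when the pluricanonical map $\Phi_{|mK_X|}$ is birational onto its image for all large $m$. The definition does not say how large $m$ has to be.

\medskip
\noindent{\bf Problem.} Bound $m$ in terms of $\dim X$ alone.
\medskip

For curves $m\geq 3$ suffices, and for surfaces $m\geq 5$ suffices by Bombieri \cite{bo}. The general case was settled by Tsuji \cite{ts1,ts2}, Hacon and McKernan \cite{hm} and Takayama \cite{ta}, along a strategy due to Tsuji. Our aim is a simpler proof of their result.

\begin{theorem}\label{main}
For each $n$ there is a positive integer $\nu_n$ with the following property. If $X$ is a smooth complex projective $n$-fold of general type and $m\geq\nu_n$, then $\Phi_{|mK_X|}$ is birational onto its image.
\end{theorem}

The existence of minimal models \cite{bchm} allows one to pass to a model on which the canonical divisor is ample, and then to argue as in \cite{ts1}. That route rests on a long theory, which itself uses extension theorems for pluricanonical forms. We work on smooth models throughout.

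For a line bundle $L$ on an $n$-fold $X$, write
\[
\mu(X,L):=n!\cdot\limsup_{j\to\infty}j^{-n}\dim H^0(X,jL)
\]
for its volume. Theorem \ref{main} has the following numerical counterpart.

\begin{theorem}\label{vol}
For each $n$ there is a number $C_n>0$ such that $\mu(X,K_X)\geq C_n$ for all smooth complex projective $n$-folds $X$ of general type.
\end{theorem}

As in the earlier proofs, the constants are not effective.

The proofs known to us, with or without minimal models, have two long steps in common (see also the accounts \cite{de,hmx}). First, a log canonical center through a general point is cut down until it is a point, by the method of Angehrn and Siu \cite{as}. This requires lifting singular divisors or metrics from the center and controlling their singularities. Second, $K_X$ is compared with the canonical bundle of the center, by Kawamata's subadjunction \cite{ka} or by the weak positivity theorems of Viehweg and Campana \cite{vi,ca}.

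We omit the first step, and replace the second by one application of the vanishing theorem. This is possible because it is enough to prove a nonvanishing statement (Theorem \ref{nonvan}): for an integer $m$ depending only on $n$,
\[
\mu(X,L)>n^n\quad\Longrightarrow\quad H^0(X,m(K_X+L))\neq0 .
\]
The section need not be nonzero at any prescribed point. So the first log canonical place $S$ that we meet will do, whatever the dimension of its center. We construct a section on the $m$-fold fiber product of $S$ over the center, restrict it to the diagonal, and extend it from $S$. Applied to the blow-up of a point, the statement gives a pencil in $|kK_X|$ with $k$ controlled by the volume. Known short arguments then finish the proof.

The tools are not ours. The extension theorem of Section 2.2 is Takayama's \cite[Theorem 4.1]{ta}. We prove it by Siu's induction \cite{si} in P\u{a}un's form \cite{pa} (cf.\ \cite{ep}), arranged so that it also yields the deformation invariance needed at the end. The fiber product trick is due to Viehweg \cite{vi}, and Koll\'ar \cite{ko} combined it with vanishing theorems. The passage from a pencil to a birational map is Koll\'ar's \cite[Theorem 4.6]{ko}, and it was applied to this problem in \cite{hm}. The final degree estimate is Tsuji's. The closest earlier arguments are Takayama's bound for the restricted volume of a center \cite[Theorem 4.5]{ta} and its use for base loci (see \cite{bbp}). Sections are also lifted through a log canonical place in \cite{cl}, where Theorem \ref{main} is an input. What we believe to be new is the reduction to nonvanishing on a single log canonical place, together with the direct construction of a section of bounded degree there.

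Section 2 proves the tools, Section 3 proves Theorems \ref{main} and \ref{vol}, and Section 4 recalls their application to the Severi--Iitaka conjecture. The ground field is $\mathbf{C}$.

\section{Preliminaries}

We identify line bundles with divisors and write them additively. A $\Q$-divisor is {\bf snc} if its support has simple normal crossings. A linear system is {\bf birational} if its map is birational onto the image. A singular variety is of general type if a resolution is, and a point counts as being of general type.

Let $\pi:Y\to X$ be a birational morphism of smooth projective varieties. We use three elementary facts (see \cite{km,la}).
\begin{enumerate}
\item[(a)] If $E\geq0$ is exceptional, then $H^0(Y,\pi^*D+E)=H^0(X,D)$.
\item[(b)] A big divisor $D$ on $X$ satisfies $D\qsim A_0+G$ with $A_0$ ample and $G\geq0$ (Kodaira's lemma), and $\pi^*A_0-E$ is ample for some arbitrarily small exceptional $E\geq0$. So for suitable $\pi$, the class $\pi^*D$ is the sum of an ample $\Q$-divisor and an effective snc $\Q$-divisor.
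\item[(c)] If $\Delta$ is snc on $X$ with coefficients in $[0,1)$, then $\lfloor\pi^*\Delta\rfloor\leq K_{Y/X}$.
\end{enumerate}

\subsection{The vanishing theorem}

\begin{theorem}[Kawamata--Viehweg, {\cite[Theorem 9.1.18]{la}}]\label{kv}
Let $M$ be a divisor on a smooth projective variety $Y$. Suppose $M\qsim P+\Theta$, where $P$ is a nef and big $\Q$-divisor and $\Theta$ is an snc $\Q$-divisor. Then $H^i(Y,K_Y+M-\lfloor\Theta\rfloor)=0$ for $i>0$.
\end{theorem}

The next lemma and its corollary are standard (cf.\ \cite{ko}).

\begin{lemma}\label{fiber}
Let $h:Z\to W$ be a surjective morphism of smooth projective varieties, let $d=\dim W$, and let $H$ be a big and free divisor on $W$. Let $M\qsim P+\Theta$ be a divisor on $Z$, where $P$ is nef and big, $\Theta\geq0$ is snc, and no component of $\lfloor\Theta\rfloor$ dominates $W$. Then every dense open subset of $W$ contains a point $w$ such that all sections of $K_Z+M+d\,h^*H$ on the fiber $Z_w$ extend to $Z$.
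\end{lemma}

\begin{proof}
Put $\mathcal F=\mathcal O_Z(K_Z+M-\lfloor\Theta\rfloor)$. By Theorem \ref{kv}, $\mathcal F(jh^*H)$ has no higher cohomology for $j\geq0$. The intersection $\Sigma$ of $d$ general members of $|H|$ is a nonempty reduced finite subset of the given open set. Its preimage $Z_\Sigma$ is smooth of codimension $d$ and misses $\lfloor\Theta\rfloor$. The Koszul resolution
\[
0\to\mathcal F\to\cdots\to\mathcal F((d-1)h^*H)^{\oplus d}\to\mathcal F(d\,h^*H)\to\mathcal F(d\,h^*H)|_{Z_\Sigma}\to0
\]
shows that every section on $Z_\Sigma$ extends. Take $w\in\Sigma$.
\end{proof}

\begin{corollary}\label{all}
Let $X$ be a smooth projective $n$-fold such that $|\nu K_X|$ is birational. Then $|mK_X+D|$ is birational for all $m\geq(n+1)\nu+2$ and all pseudoeffective divisors $D$.
\end{corollary}

\begin{proof}
After blowing up, the moving part $|H|$ of $|\nu K_X|$ is free. The divisor $M=(m-1)K_X+D-(n+1)H$ is big. Choose a birational morphism $h:Z\to X$ as in (b) for $M$, and apply Lemma \ref{fiber} to $h^*M$. By (a), the divisor $K_X+M+nH=mK_X+D-H$ has a nonzero section. Since $|H|$ is birational, so is $|mK_X+D|$.
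\end{proof}

\subsection{An extension theorem}

In this subsection $Y$ is a smooth projective variety of dimension $n\geq2$, and $S\neq0$ is a smooth divisor, possibly disconnected. We fix a $\Q$-divisor $\Delta$ with coefficients in $[0,1)$, having no component in common with $S$, such that $S+\Delta$ is snc.

Call a $\Q$-divisor $A$ {\bf admissible} if it is nef and $A-\varepsilon S$ is pseudoeffective for some $\varepsilon>0$. Ample divisors are admissible. So is $S$, if it is a fiber of a morphism onto a curve.

\begin{lemma}\label{step}
Let $M$ and $R$ be divisors on $Y$ with $R\qsim cM+\Delta+A$, where $c>0$ is rational and $A$ is admissible. Suppose that a linear system $\Lambda\subset|M|$ restricts on $S$ to a fixed divisor $G$ plus a free ample system. Then every section $\sigma$ of $(K_Y+S+R)|_S$ which vanishes along $cG$ extends to $Y$.
\end{lemma}

\begin{proof}
Take a resolution $\rho:Y'\to Y$ such that $\rho^*\Lambda=\Lambda'+F$ with $\Lambda'$ free and $S'+F+\rho^*\Delta$ snc, where $S'$ is the strict transform of $S$. Let $M'$ be the class of $\Lambda'$. Comparing fixed and free parts on $S'$, we see that $F|_{S'}=\rho^*G$ and that $M'|_{S'}$ is nef and big. Put
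\[
P=cM'+\rho^*A,\qquad\Theta=cF+\rho^*\Delta ,
\]
so that $\rho^*R\qsim P+\Theta$. The divisor $P$ is nef. It is also big, since
\[
P^n\geq(cM')^{n-1}\cdot\rho^*A\geq\varepsilon\,(cM')^{n-1}\cdot S'>0 .
\]
By Theorem \ref{kv}, every section of $K_{Y'}+S'+\rho^*R-\lfloor\Theta\rfloor$ on $S'$ extends to $Y'$.

Regard $\rho^*\sigma$ as a section of $K_{S'}+\rho^*R|_{S'}$. By (c), applied to $\Delta|_S$, its divisor is
\[
\rho^*(\sigma)+K_{S'/S}\ \geq\ \lfloor\rho^*(\sigma)+\rho^*\Delta|_{S'}\rfloor\ \geq\ \lfloor\Theta\rfloor|_{S'}
\]
on each component where it is not identically zero. Hence it extends to a section of $K_{Y'}+S'+\rho^*R$. As $\rho$ is an isomorphism over the complement of a set of codimension at least two in $Y$, this gives an extension of $\sigma$.
\end{proof}

\begin{theorem}\label{ext}
Let $L\qsim\Delta+A$ be a divisor with $A$ admissible. Put $N=K_Y+S+L$ and let $m\geq2$. Choose a divisor $B$ such that $H^1(Y,B-S)=0$ and $pN+B$ is very ample for $0\leq p<m$. Let $s_1,s_2,\ldots\in H^0(S,mN)$ be sections, none of which vanishes identically on a component of $S$.
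\begin{enumerate}
\item For $q\geq0$ and $0\leq p<m$, every element of $s_1\cdots s_q\cdot H^0(S,pN+B)$ extends to a section of $(qm+p)N+B$ on $Y$.
\item If $A$ is ample, then $s_1$ extends to a section of $mN$ on $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove 1 by induction on $j=qm+p$. The case $j=0$ holds by the choice of $B$. If the assertion holds for $j$, the extensions form a linear system $\Lambda_j\subset|jN+B|$. It restricts on $S$ to the divisor of $s_1\cdots s_q$ plus a very ample system. Apply Lemma \ref{step} with $M=jN+B$, $c=1$ and $R=M+L$. It shows that every section of $(j+1)N+B$ on $S$ which is divisible by $s_1\cdots s_q$ extends. This includes the assertion for $j+1$.

For 2, take all $s_i$ equal to $s_1$. Put $c=(m-1)/(qm)$, with $q$ so large that $A-cB$ is ample. Then
\[
R:=(m-1)N+L\qsim c\,(qmN+B)+\Delta+(A-cB).
\]
The system $\Lambda_{qm}$ has the fixed divisor $G=q\,(s_1)$ on $S$, and $cG\leq(s_1)$. Since $K_Y+S+R=mN$, Lemma \ref{step} extends $s_1$.
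\end{proof}

\subsection{Families of varieties of general type}

The three lemmas below are well known, the first being due to Siu \cite{si}. Here a {\bf family} is a smooth projective morphism with connected fibers onto a smooth quasi-projective variety.

\begin{lemma}\label{deform}
If one fiber of a family is of general type, then all fibers are.
\end{lemma}

\begin{proof}
Let $S$ be a fiber of general type, of dimension $d\geq1$, and let $S_1$ be any other fiber. Join the two base points by a curve, normalize it, and compactify. We obtain a morphism $f$ from a smooth projective variety $Y$ onto a smooth curve, having $S$ and $S_1$ among its fibers.

Apply Theorem \ref{ext} with $\Delta=0$ and $L=A=S$. Then $N=K_Y+2S$ restricts to the canonical bundle on $S$ and on $S_1$. Choose $m\geq2$ such that $H^0(S,mK_S)$ contains $d+1$ algebraically independent sections. Their monomials of degree $q$, multiplied by a fixed nonzero section of $B|_S$, extend to $Y$ by part 1. The extensions are linearly independent over the function field of the curve, because their restrictions to $S$ are linearly independent. So $f_*\mathcal O_Y(qmN+B)$ has rank at least $\binom{q+d}{d}$. By semicontinuity,
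\[
\tbinom{q+d}{d}\leq h^0(S_1,qmK_{S_1}+B)\leq h^0(S_1,qmK_{S_1})+O(q^{d-1}),
\]
where the second inequality comes from restricting to a general member of $|B|$. Thus $K_{S_1}$ is big.
\end{proof}

\begin{lemma}\label{general}
Let $X$ be a smooth projective variety of general type. Then every subvariety through a very general point of $X$ is of general type.
\end{lemma}

\begin{proof}
Stratifying the Hilbert scheme and resolving, we find countably many families $U\to T$ with morphisms $e:U\to X$, birational onto the image on each fiber, such that every subvariety is the image of some fiber. A very general point lies in $e(U)$ only if $e$ is dominant. In that case, cut $T$ by general hyperplanes until $e$ is dominant and generically finite. Then $K_U-e^*K_X$ is effective, so a general fiber is of general type. By Lemma \ref{deform}, so is every fiber of the original family.
\end{proof}

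\begin{lemma}\label{bounded}
Given $n$ and $\delta$, there is an integer $b(n,\delta)$ with the following property. If a smooth projective $n$-fold $X$ of general type is birational to a projective variety of degree at most $\delta$, then $|\ell K_X|$ is birational for some $\ell\leq b(n,\delta)$.
\end{lemma}

\begin{proof}
By general projection, $X$ is birational to a hypersurface of degree at most $\delta$ in $\PP^{n+1}$. By resolution, generic smoothness and Noetherian induction, the integral hypersurfaces of this kind are birational to the fibers of finitely many families $U\to T$. By Lemma \ref{deform}, we need only consider families in which every fiber is of general type. Such a base $T$ is the union of the sets
\[
T_\ell=\{t\in T:\ |\ell K_{U_t}|\text{ is birational}\},
\]
which are constructible by generic base change. Since $\mathbf C$ is uncountable, finitely many of them cover $T$.
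\end{proof}

\subsection{Positivity via fiber products}

The following statement takes the place of subadjunction and weak positivity.

\begin{theorem}\label{pos}
Let $g:S\to V$ be a surjective morphism from a smooth projective variety onto a projective variety of dimension $d$. Suppose that $|\nu K_W|$ is birational for a resolution $W$ of $V$. Let $L\qsim A+\Delta$ be a divisor on $S$, where $A$ is ample and $\Delta$ is snc with coefficients in $[0,1)$. If $K_S+L$ has a nonzero section on the general fiber of $g$, then
\[
H^0(S,m(K_S+L))\neq0\qquad\text{for every }m>d\nu .
\]
\end{theorem}

\begin{proof}
{\it Step 1. A section over an open set.}
Blowing up $W$, we may assume that the moving part $|H|$ of $|\nu K_W|$ is free. As $m-1\geq d\nu$, there is an effective $\Q$-divisor $F\qsim(m-1)K_W-dH$.

Choose a dense open set $W^\circ\subset V$ over which $W\to V$ is an isomorphism, and regard it also as a subset of $W$. Shrink it so that it misses $F$, so that $S^\circ=g^{-1}(W^\circ)$ and all strata of $\Delta|_{S^\circ}$ are smooth over it, and so that $K_S+L$ has a nonzero section on every fiber over it.

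Let $Z^\circ$ be the connected component of the $m$-fold fiber product
\[
S^\circ\times_{W^\circ}\cdots\times_{W^\circ}S^\circ
\]
which contains the diagonal. Denote its projections by $p_i$ and its map to $W^\circ$ by $h$. Then $Z^\circ$ is smooth, the divisor $\sum p_i^*\Delta$ on it is snc with coefficients in $[0,1)$, and there is a canonical isomorphism
\begin{equation}\label{can}
K_{Z^\circ}+(m-1)h^*K_W\ \simeq\ \sum_{i=1}^m p_i^*K_S .
\end{equation}

Take a smooth projective compactification $Z$ of $Z^\circ$ such that $p_i:Z\to S$ and $h:Z\to W$ are morphisms and $\Theta=\sum p_i^*\Delta+h^*F$ is snc. Since $Z^\circ$ is proper over $W^\circ$, we have $Z^\circ=h^{-1}(W^\circ)$. So no component of $\lfloor\Theta\rfloor$ dominates $W$. The divisor $P=\sum p_i^*A$ is nef and big, because $(p_1,\ldots,p_m)$ embeds $Z^\circ$ in $S^m$. Apply Lemma \ref{fiber} to
\[
M=\sum p_i^*L+h^*\big((m-1)K_W-dH\big)\qsim P+\Theta .
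\]
It gives a point $w\in W^\circ$ and, for a nonzero section $\sigma$ of $K_S+L$ on $S_w$, a section
\[
\eta\in H^0\Big(Z,\ K_Z+(m-1)h^*K_W+\sum p_i^*L\Big)
\]
whose restriction to $Z_w$ corresponds to $p_1^*\sigma\cdots p_m^*\sigma$ under (\ref{can}). Restricting $\eta$ to the diagonal by means of (\ref{can}), we obtain $s\in H^0(S^\circ,m(K_S+L))$. It is nonzero, since $s|_{S_w}=\sigma^m$.

\medskip
{\it Step 2. The section $s$ has no poles.}
Let $z$ be a general point of a prime divisor in $S\setminus S^\circ$. It suffices to show that $s$ is holomorphic near $z$.

Outside a set of codimension at least two, the rational map $S\dashrightarrow W$ is a morphism, and the kernel of its differential is a subbundle of $T_S$, being a saturated subsheaf. This subbundle is involutive. By the Frobenius theorem, $z$ has a polydisc neighborhood $U=U'\times U''$, with $\dim U'=d$, on which the map to $W$ is the projection to $U'$ followed by a holomorphic map $\phi:U'\to W$.

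Let $U_m=U'\times(U'')^m$, with its $m$ projections $q_i$ to $U$. Over $\phi^{-1}(W^\circ)$, the map $(q_1,\ldots,q_m)$ is an open embedding into $Z^\circ$. It therefore defines a meromorphic map $U_m\dashrightarrow Z$, which is holomorphic outside a set of codimension at least two. Pulling back $\eta$ and using Hartogs' theorem, we get a holomorphic section on $U_m$ of
\[
K_{U_m}+(m-1)\phi^*K_W+\sum q_i^*L .
\]
The Jacobian of $\phi$ is a holomorphic map $\phi^*K_W\to K_{U'}$, and
\[
K_{U_m}+(m-1)K_{U'}\simeq\sum q_i^*K_U .
\]
Together they turn this section into a holomorphic section of $\sum q_i^*(K_S+L)$ on all of $U_m$. Over $W^\circ$ this operation is the isomorphism (\ref{can}). So the restriction to the diagonal $U\subset U_m$ is a holomorphic extension of $s$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{vol}}

We argue by induction on $n$, starting from $\nu_1=3$. Let $n\geq2$, and let $\nu$ be an integer such that $|\nu K_W|$ is birational for all smooth projective $W$ of general type with $\dim W<n$. Until the end of this section we fix
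\[
m:=n\nu+2,
\]
and $X$ denotes a smooth projective $n$-fold of general type.

\subsection{A nonvanishing theorem}

\begin{theorem}\label{nonvan}
If $L$ is a divisor on $X$ with $\mu(X,L)>n^n$, then $H^0(X,m(K_X+L))\neq0$.
\end{theorem}

\begin{proof}
Write $L\qsim A_0+G$ as in (b). Choose $x\notin\Supp G$ such that all subvarieties through $x$ are of general type (Lemma \ref{general}). Vanishing to order $a$ at $x$ imposes $\binom{a+n-1}{n}$ linear conditions. So there is an effective $D\qsim L$ with $\operatorname{mult}_xD>n$.

We select a log canonical place by the usual perturbation argument. Let $\pi:Y\to X$ be a sequence of blow-ups, starting with that of $x$, such that the exceptional locus and $\pi^*(D+G)$ are supported on an snc divisor $\sum E_i$. Put $I=\{i:x\in\pi(E_i)\}$ and write
\[
K_{Y/X}=\sum k_iE_i,\qquad\pi^*D=\sum a_iE_i,\qquad\pi^*L\qsim A+\sum b_iE_i .
\]
By (b) and the choice of $x$, we can take $A$ ample, all $b_i\geq0$, and $b_i<1$ for $i\in I$. For $0\leq t\leq1$ put
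\[
\gamma_i(t)=ta_i+(1-t)b_i-k_i .
\]
Then $\gamma_i(0)<1$ for all $i\in I$, while $\gamma_i(1)>1$ for the divisor coming from the blow-up of $x$. Let $t\in(0,1)$ be the least number with $\max_{i\in I}\gamma_i(t)=1$; it is rational. We may assume that the maximum is attained by only one index, say $0$. Indeed, it is enough to increase $b_0$ slightly, which keeps $A$ ample, and to choose $t$ again.

Set $S=E_0$ and $\Gamma=\sum_{i\neq0}\gamma_i(t)E_i$. Then
\[
\pi^*(K_X+L)\qsim K_Y+S+\Gamma+(1-t)A .
\]
Hence the divisor $N:=\pi^*(K_X+L)-\lfloor\Gamma\rfloor$ has the form
\[
N=K_Y+S+L',\qquad L'\qsim(1-t)A+\{\Gamma\}.
\]

The variety $V=\pi(S)$ contains $x$, so it is of general type, and $\dim V<n$. If $E_i$ with $i\neq0$ meets the general fiber $S_w$ of $S\to V$, then $\pi(E_i)\supset V\ni x$, and so $\gamma_i(t)<1$. Therefore
\[
(K_S+L'|_S)|_{S_w}\sim N|_{S_w}\sim-\lfloor\Gamma\rfloor|_{S_w}\geq0 .
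\]
By Theorem \ref{pos}, $mN$ has a nonzero section on $S$. By Theorem \ref{ext}, it extends to $Y$. Finally $-\lfloor\Gamma\rfloor\leq K_{Y/X}$, so (a) gives
\[
0\neq H^0(Y,mN)\subset H^0(X,m(K_X+L)).\qedhere
\]
\end{proof}

\subsection{Use of a pencil}

\begin{lemma}\label{pencil}
If $\lambda$ is a positive integer with $\lambda^n\mu(X,K_X)>2n^n$, then $h^0(X,kK_X)\geq2$ for $k=m(\lambda+1)$.
\end{lemma}

\begin{proof}
Let $\pi:X'\to X$ be the blow-up of an arbitrary point $y$, with exceptional divisor $E$, and put $L=\lambda\pi^*K_X-nE$. Counting conditions at $y$ gives
\[
\mu(X',L)\geq\lambda^n\mu(X,K_X)-n^n>n^n .
\]
Since $K_{X'}+L=(\lambda+1)\pi^*K_X-E$, Theorem \ref{nonvan} on $X'$ gives a nonzero section of $kK_X$ which vanishes at $y$. As $y$ is arbitrary, these sections are not all proportional.
\end{proof}

\begin{lemma}\label{bir}
If $h^0(X,kK_X)\geq2$, then $|\ell K_X|$ is birational for $\ell=2m+(m+1)k$.
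\end{lemma}

\begin{proof}
After blowing up, a pencil in $|kK_X|$ defines a morphism $f:X\to\PP^1$, and $K_X\qsim A+\Gamma$ with $A$ ample and $\Gamma\geq0$ snc. Let $S$ be a general fiber of $f$, possibly disconnected. Then $S+\Gamma$ is snc and $kK_X-S$ is effective. Put
\[
L=K_X-\lfloor\Gamma\rfloor\qsim A+\{\Gamma\},\qquad N=K_X+S+L .
\]
Both $K_S=K_X|_S$ and $L|_S$ are big on each component of $S$. By the choice of $\nu$ and Corollary \ref{all}, the complete linear system of $mN|_S=mK_S+mL|_S$ is birational on each component.

The sections which vanish identically on no component span $H^0(S,mN)$. So $H^0(X,mN)\to H^0(S,mN)$ is surjective by Theorem \ref{ext}. Thus $\Phi_{|mN|}$ is birational on each component of $S$ and separates the components. It follows that $(f,\Phi_{|mN|})$ is birational onto its image, and hence that $|mN+S|$ is birational. The lemma follows, because
\[
\ell K_X-(mN+S)=m\lfloor\Gamma\rfloor+(m+1)(kK_X-S)
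\]
is effective.
\end{proof}

\subsection{Estimate of the degree}

Put $\mu_0=\mu(X,K_X)$. Suppose that $|\ell K_X|$ is birational, and let $|H|$ be its moving part on a model where this is free. Then
\begin{equation}\label{deg}
1\leq\deg\Phi_{|\ell K_X|}(X)=H^n\leq\ell^n\mu_0 ,
\end{equation}
since $H^n$ is the volume of $H$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda$ be the least positive integer with $\lambda^n\mu_0>2n^n$. By Lemmas \ref{pencil} and \ref{bir}, $|\ell K_X|$ is birational for some $\ell\leq C\lambda$, where $C=2m(m+2)$ depends only on $n$.

If $\lambda=1$, then $\ell\leq C$. If $\lambda\geq2$, then
\[
\lambda^n\mu_0\leq2^n(\lambda-1)^n\mu_0\leq2^{n+1}n^n .
\]
In this case (\ref{deg}) shows that $X$ is birational to a variety of degree at most $\delta=2^{n+1}n^nC^n$, and Lemma \ref{bounded} applies.

In both cases, $|\ell' K_X|$ is birational for some $\ell'\leq\max\{C,b(n,\delta)\}$. By Corollary \ref{all}, the theorem holds with
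\[
\nu_n=(n+1)\max\{C,b(n,\delta)\}+2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{vol}]
Take $\ell=\nu_n$ in (\ref{deg}). This gives $\mu_0\geq\nu_n^{-n}$.
\end{proof}

\section{The Severi--Iitaka conjecture}

We close with the standard application, on which nothing above depends.

\begin{theorem}
A smooth projective variety admits only finitely many dominant rational maps to varieties of general type, up to birational transformations of the targets.
\end{theorem}

This follows from Theorem \ref{main} and Maehara's work \cite[Proposition 6.5]{ma}, as noted in \cite{ts2} and \cite[Corollary 1.4]{hm}. We claim no simplification of that deduction.

\end{document}
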